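\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\bA{\mathbb A}
\def\cA{\mathcal A}
\def\cH{\mathcal H}
\def\cI{\mathcal I}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\vep{\varepsilon}
\newcommand{\tent}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[PDE-constrained measures and null projections]{On polars of
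PDE-constrained measures on sets with null projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{primary 28A75; secondary 28A78, 35E20, 42B10.}
\keywords{$\cA$-free measure, wave cone, integral-geometric measure, projection}

\begin{abstract}
We derive a constraint for the polar of a measure solving a linear system with
constant coefficients on sets of zero $k$-dimensional integral-geometric
measure. The polar belongs to the sweeping cone, which is defined in this paper
and which can be strictly smaller than the $k$-wave cone of Arroyo-Rabasa, De
Philippis, Hirsch and Rindler. We also prove that the new cone is optimal: for
the iterated divergence, every interior point of it is a limit of such polars.
In particular, the flat solutions of dimension $k-1$ are not the only
obstruction to having projections of positive measure. The proof of the
constraint combines magnifications of the measure with the multilinear
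restriction theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A vector measure $\mu$ is called $\cA$-free if it solves the constant
coefficient system $\cA\mu=0$. Gradients of functions of bounded variation,
strains of functions of bounded deformation and cycles are standard examples.
The equation restricts the values which the polar $d\mu/d|\mu|$ can take on
small sets. De Philippis and Rindler \cite{DR} proved that, on Lebesgue null
sets, the polar lies in the wave cone of $\cA$. Arroyo-Rabasa, De Philippis,
Hirsch and Rindler \cite[Theorem 1.3]{ADHR} extended this to all dimensions: if
almost all projections of a Borel set onto $k$-planes are null, then on this set
the polar lies in the $k$-wave cone $\Lambda^k$ (for the definitions of the
cones, see Definition~\ref{cones}).

The obvious examples for testing this theorem are constant measures on
$(k-1)$-planes. Their polars form a cone $\cN^{k-1}\subset\Lambda^k$. It is
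observed in \cite{ADHR} that the resulting bounds match for first order systems
and for scalar equations of second order, but that there is a gap already for
$\partial_1^3+\partial_2^3+\partial_3^3$ in $\R^3$. The optimality of the theorem
for equations of higher order was left open, and it was conjectured that, as far
as Hausdorff dimension is concerned, the flat examples are extremal. Dimension
bounds in this direction were obtained by Ayoush and Wojciechowski \cite{AW},
Stolyarov \cite{St} and Ayoush \cite{Ay}. Recently, Arroyo-Rabasa \cite{AR}
studied complex-elliptic potentials, and De Philippis, Gennaioli, Pigati and
Rindler \cite{DGPR} proved quantitative bounds for first order systems. For sets
with null projections, we know of no earlier improvement of $\Lambda^k$, and of
no earlier example whose polar lies outside $\cN^{k-1}$.

In this paper, we show that neither of the two cones is the right one for such
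sets. We introduce the sweeping cone $\Gamma^k$, which lies between them. In
Theorem~\ref{main}, we prove that $\Lambda^k$ may be replaced by $\Gamma^k$ for
every operator. This gives absolute continuity with respect to the
integral-geometric measure for new classes of equations, see
Corollary~\ref{corollary}. In Theorem~\ref{theorem2}, we prove a converse for the
iterated divergence $\Div^n$, for all $n$, $k$ and $d$: polars arbitrarily close
to any given interior point of $\Gamma^k$ occur on compact sets with null
projections. Finally, in Section~\ref{examples}, we show that both inclusions in
$\cN^{k-1}\subset\Gamma^k\subset\Lambda^k$ may be strict, and we explain what
remains open.

\section{Results}\label{results}

Fix integers $1\le k<d$ and $n\ge1$. Let
$\cA:=\sum_{|\alpha|\le n}A_\alpha\partial^\alpha$, where the $A_\alpha$ are
linear maps between two fixed Euclidean spaces, and let
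$\bA(\xi):=\sum_{|\alpha|=n}A_\alpha\xi^\alpha$. We denote by $G(d,k)$ the
Grassmannian of $k$-planes in $\R^d$, and by $P_W$ and $P_W^\perp$ the orthogonal
projections onto $W$ and $W^\perp$. A Borel set $E$ has zero integral-geometric
measure, $\cI^k(E)=0$, if and only if $\cH^k(P_\pi E)=0$ for almost all
$\pi\in G(d,k)$.

\begin{definition}\label{cones}
Set $Z_v:=\{\xi\in\R^d\mid\bA(\xi)v=0\}$ and
$\cW_j(v):=\{W\in G(d,j)\mid W^\perp\subset Z_v\}$. Define
\begin{align*}
\cN^j&:=\{v\mid\cW_j(v)\ne\emptyset\},\\
\Lambda^k&:=\{v\mid\pi\cap Z_v\ne\{0\}\text{ for all }\pi\in G(d,k)\},\\
\Gamma^k&:=\{v\mid\text{for all }\pi\in G(d,k),\text{ there is }W\in\cW_k(v)
\text{ with }\pi\cap W^\perp\ne\{0\}\}.
\end{align*}
We call $\Gamma^k$ the \emph{sweeping cone}.
\end{definition}

\begin{remark}
We have $W\in\cW_j(v)$ exactly when the principal part of $\cA$ annihilates
$v\cH^j|_W$. For $k$-planes, $\pi\cap W^\perp\ne\{0\}$ exactly when $P_\pi$ is not
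injective on $W$. Thus $v\in\Gamma^k$ means that every projection collapses some
flat $k$-dimensional solution with polar $v$. A subspace of dimension $d-k+1$
meets every $k$-plane nontrivially, and so
$\cN^{k-1}\subset\Gamma^k\subset\Lambda^k\cap\cN^k$.
\end{remark}

\begin{theorem}\label{main}
Let $\mu$ be an $\cA$-free Radon measure on an open set $U\subset\R^d$, and let
$E\subset U$ be a Borel set with $\cI^k(E)=0$. Then
\[
\frac{d\mu}{d|\mu|}(x)\in\Gamma^k\quad\text{for $|\mu|$-almost all }x\in E.
\]
\end{theorem}

\begin{corollary}\label{corollary}
If $\cW_k(v)$ is at most countable for every $v\ne0$, then $|\mu|\ll\cI^k$ for
every $\cA$-free measure $\mu$.
\end{corollary}

\begin{proof}
For a fixed $W$, we have $\pi\cap W^\perp=\{0\}$ for almost all $\pi$. Hence
$\Gamma^k=\{0\}$.
\end{proof}

Theorem~\ref{main} will be deduced from an estimate for positive measures which
almost solve a scalar equation. Let $\cP$ be a compact family of real homogeneous
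polynomials of degree $2n$, none of which vanishes identically on a subspace of
dimension $d-k+1$. Unless otherwise stated, implicit constants depend only on
$d$, $n$ and $\cP$. Balls are open. Let $\cT_j(x,r)$ consist of those
$\varphi\in C_c^\infty(B(x,r))$ for which $r^i|\nabla^i\varphi|\le1$ for all
$i\le j$. For a positive Radon measure $\nu$ and $B=B(x,r)$, define
\begin{align*}
m(x,r)&:=\nu(B),\qquad
b(x,r):=\min_Lr^{-2}\int_B\dist(y,L)^2\,d\nu(y),\\
\gamma_W(x,r)&:=r^{-2}\iint_{B\times B}|P_W^\perp(y-z)|^2\,d\nu(y)\,d\nu(z),\\
\delta_W(x,r)&:=\sup\Bigl\{r\Bigl|\int\partial_u\varphi\,d\nu\Bigr|\ \Big|\
\varphi\in\cT_{n_0}(x,r),\ u\in W,\ |u|=1\Bigr\},\\
e(x,r)&:=\min_{p\in\cP}\ \sup_{\varphi\in\cT_{2n+1}(x,r)}
r^{2n}\Bigl|\int p(\partial)\varphi\,d\nu\Bigr|.
\end{align*}
Here $L$ runs over affine $k$-planes, and $n_0=n_0(d,n)\ge2$ is fixed in
Lemma~\ref{flat}. Let $\gamma$ and $\delta$ be the minima of $\gamma_W$ and
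$\delta_W$ over $W\in G(d,k)$. Then $\gamma=2mb$, and a plane which is optimal for
$b$ is parallel to one which is optimal for $\gamma$. Further, $b\le m$,
$\delta\le m$ and $e\lesssim m$. Each of these coefficients $g$ satisfies
$g(x,r)\le C_Rg(y,Rr)$ whenever $B(x,r)\subset B(y,Rr)$, which we use without
comment.

Given a $\frac14$-Lipschitz function $\omega\colon\R^d\to[0,\infty)$, set
$X_r:=\{\omega\le r\}$ and
\[
\av g_t(r):=r^{-d-t}\int_{X_r}g(x,r)\,dx,\qquad
\tent g:=\int_0^\infty\av g_k(r)\,\frac{dr}r.
\]
Note that $X_r+B(0,Rr)\subset X_{Rr}$ for $R\ge2$. Also
$X_{\rho r}+B(0,r/8)\subset X_r$ for $\rho\le\frac12$, so that, for $G\ge0$,
\begin{equation}\label{average}
\int_{X_{\rho r}}G(y)\,dy\lesssim r^{-d}\int_{X_r}\int_{B(x,r/8)}G(y)\,dy\,dx.
\end{equation}
If $\nu$ is finite and $\inf\omega>0$, then $\tent{m^2}<\infty$.

\begin{proposition}\label{square}
There is $0<\lambda\le\frac14$, depending only on $d$, $n$ and $\cP$, such that,
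for all finite measures $\nu$ and all $\lambda$-Lipschitz $\omega$ with
$\inf\omega>0$,
\[
\int\frac{m(x,\omega(x)/5)}{\omega(x)^k}\,d\nu(x)+\tent\gamma\lesssim\tent{e^2}.
\]
\end{proposition}

The proof has two ingredients. The first is a compactness argument for
magnifications of $\nu$, in the tradition of Furstenberg \cite{Fu}, combined with
a version of the broad--narrow dichotomy of Bourgain and Guth \cite{BG}. The
second is an excess decay and a monotonicity formula modelled on those of Allard
\cite{Al}. The numbers $b$ are $L^2$ flatness coefficients as in \cite{DS}. We
need the multilinear restriction theorem of Bennett, Carbery and Tao
\cite[Theorem 1.16 and Section 5]{BCT}.

\begin{theorem}\label{BCT}
Let $w_0,\dots,w_k\in\R^d$ be linearly independent unit vectors. Let $E_i$ be the
Fourier extension operator of a smooth compact piece of hypersurface whose normals
are sufficiently close to $w_i$. Then, for all $\vep>0$, there is $C$ such that,
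for all $R\ge1$ and all $g_i\in L^2$,
\[
\int_{B(0,R)}\prod_{i=0}^k|E_ig_i|^{2/k}\le CR^\vep\prod_{i=0}^k\|g_i\|_2^{2/k}.
\]
\end{theorem}

Set $N:=2d+4$. By a \emph{solution} we mean a positive measure $\sigma$ on $\R^d$
such that $\sigma(B(0,R))=O(R^N)$ and $p(\partial)\sigma=0$ for some $p\in\cP$. It
is \emph{narrow} if $\spt\hat\sigma\subset W^\perp$ for some $W\in G(d,k)$, and
\emph{broad} otherwise.

\begin{lemma}\label{algebra}
If $\sigma$ is a broad solution, there are points $\xi_0,\dots,\xi_k$ in
$\spt\hat\sigma$ and real polynomials $q_0,\dots,q_k$ vanishing on
$\spt\hat\sigma$ such that the vectors $\nabla q_i(\xi_i)$ are linearly
independent. Moreover, $\sigma$ is not carried by an affine $k$-plane.
\end{lemma}

\begin{proof}
Let $I$ be the ideal of real polynomials vanishing on $S:=\spt\hat\sigma$, and let
$W$ be the span of the vectors $\nabla q(\xi)$ with $q\in I$ and $\xi\in S$. If
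$u\perp W$, then $\partial_uI\subset I$. By Taylor's formula, every $q\in I$
vanishes on $S+W^\perp$. Since $p\in I$ is homogeneous, it vanishes on
$\R\xi+W^\perp$ for all $\xi\in S$, so these subspaces have dimension at most
$d-k$. If $\dim W\le k$, this forces $\dim W=k$ and $S\subset W^\perp$, which is
excluded. If $\sigma$ is carried by a translate of some $W\in G(d,k)$, then
$S=S+W^\perp$, and the same reasoning gives $S\subset W^\perp$.
\end{proof}

\begin{lemma}\label{narrow}
There are $C,c>0$ such that every narrow solution satisfies, for
$0<\rho<\frac18$ and $R\ge2$,
\begin{gather}
\int_{B(0,1/8)}m(z,\rho)^2\,dz\le C\rho^{d+k}m(0,1)^2,\label{narrowa}\\
\int_{B(0,R)}\frac{\gamma(z,1)\delta(z,1)}{m(z,2)}\,dz\le
CR^{-c}\int_{B(0,2R)}\gamma(z,2)\,dz,\label{narrowb}
\end{gather}
with the convention $0/0=0$.
\end{lemma}

\begin{proof}
Write $z=(x,y)\in W\times W^\perp$. For $0\le\chi\in C_c^\infty(W^\perp)$, the
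Fourier transform of the projection of $\chi\sigma$ onto $W$ is supported at the
origin. So this projection is a polynomial of degree at most $N$. Applying the
Radon--Nikodym theorem to its coefficients gives $d\sigma=a(x,y)\,dx\,d\tau(y)$,
where each $a(\cdot,y)$ is a nonnegative polynomial of degree at most $N$.

For nonnegative polynomials of bounded degree on a ball $B$ of radius $R$, the
mean over $B$ and the suprema over $B$ and $2B$ are comparable. Moreover,
$R|\nabla P|\lesssim\sup P$ and $\sup P\sup Q\lesssim\sup PQ$. By the Remez
inequality \cite{BrG}, the set $\{P\le t\sup P\}$ has relative measure
$O(t^{1/N})$ in $B$ if $P\ne0$ has degree at most $N$.

Let $\tau'$ be the projection onto $W^\perp$ of the restriction of $\sigma$ to
$\{|x|<\frac12,|y|<\frac12\}$. Then $m(z,\rho)\lesssim\rho^k\tau'(B(y,\rho))$ for
$|z|<\frac18$, and \eqref{narrowa} follows.

Let $D(z):=\{(x',y')\mid|x'-x|<1,\ |y'-y|<1\}$, so that
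$B(z,1)\subset D(z)\subset B(z,2)$. The functions
\[
P_y(x):=\sigma(D(z))\quad\text{and}\quad
Q_y(x):=\iint_{D(z)\times D(z)}|y'-y''|^2\,d\sigma\,d\sigma
\]
are polynomials in $x$, and $\gamma(z,1)\le Q_y(x)$. We claim that
$Q_y(x)\lesssim\gamma(z,2)$. Indeed, let $V\in G(d,k)$ and $h\in W^\perp$ with
$0<|h|<2$. The space $W+\R h$ contains a unit vector orthogonal to $V$, whence the
supremum of $|P_V^\perp(u+h)|$ over $u\in W$, $|u|\le1$, is at least $|h|/2$.
Take $h=y'-y''$. The inequality for products of polynomials in $(x',x'')$ now
gives $Q_y(x)\lesssim\gamma_V(z,2)$.

For $|x|<R$, we have
$\delta(z,1)\le\int_{D(z)}|\nabla_xa|\lesssim R^{-1}\sup_{|x|<R}P_y$. Thus
$\delta(z,1)/m(z,2)$, which is always at most $1$, is $O(R^{-1/2})$ outside a set
of points $x$ of relative measure $O(R^{-1/(2N)})$. Since the supremum of $Q_y$
over $|x|<R$ is comparable to its mean, integration in $x$ and then in $y$ gives
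\eqref{narrowb}.
\end{proof}

We say that $s\in[0,k]$ is \emph{admissible} if there is $C$ such that
\begin{equation}\label{admissible}
\int_{B(x,R)}m(y,r)^2\,dy\le Cr^d(r/R)^sm(x,4R)^2
\end{equation}
whenever $0<r\le R$ and $p(\partial)\nu=0$ in $B(x,4R)$ for some $p\in\cP$.
Clearly, $0$ is admissible. Set $\kappa:=1/(k+3)$.

\begin{lemma}\label{broad}
Let $s$ be admissible and let $\sigma$ be a broad solution. There are Schwartz
functions $\psi_0,\dots,\psi_k$ with $\psi_i*\sigma(0)=1$ and an integer $C$,
depending on $\sigma$, such that, for all $R\ge C$,
\[
\int_{B(0,R)}\min_i|\psi_i*\sigma|^2\le
C\min\bigl\{R^{-s-\kappa}m(0,CR)^2,\ R^{-s-\kappa/2}\gamma(0,CR)\bigr\}.
\]
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\sigma$. We omit errors which are
$O(R^{-j})$ for all $j$. This is harmless, since $m(0,R)\gtrsim1$ and
$b(0,R)\gtrsim R^{-2}$ for large $R$ by Lemma~\ref{algebra}.

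Let $\xi_i$ and $q_i$ be as in Lemma~\ref{algebra}, and let $w_i$ be the direction
of $\nabla q_i(\xi_i)$. There is $c>0$ such that every $W\in G(d,k)$ satisfies
$\dist(w_i,W)\ge c$ for some $i$. Set $C_1:=30/c$. Let $\chi_i$ be a bump function
on a small ball around $\xi_i$. The distribution $\chi_i\hat\sigma\ne0$ has finite
order and is supported in $\{q_i=0\}$, so there is a largest $j\ge0$ with
$q_i^j\chi_i\hat\sigma\ne0$. Let $\psi_i$ be a multiple of a translate of the
inverse Fourier transform of $q_i^j\chi_i$, chosen so that $F_i:=\psi_i*\sigma$
satisfies $F_i(0)=1$. Then $q_i\hat F_i=0$. By \eqref{admissible} with $r=1$,
\begin{equation}\label{energy}
\int_{B(x,4R)}|F_i|^2\lesssim R^{-s}m(x,20R)^2\quad\text{for }|x|\le C_1R.
\end{equation}

Fix $i$ and use coordinates $(x',t)$ with $t$ along $w_i$. If the ball is small,
then near it $\{q_i=0\}$ is the graph of a function $h(\xi')$ with
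$|\nabla h|\le1/(C_1+2)$, and Theorem~\ref{BCT} applies to these graphs. The
equation $q_i\hat F_i=0$ gives $F_i(\cdot,t)=K_{t-t_0}*F_i(\cdot,t_0)$, where
$\hat K_t$ is $\exp(\sqrt{-1}\,th)$ times a fixed cutoff. The kernel $K_t(x')$
decays rapidly in the region $|x'|\ge2|t|/(C_1+2)$. Given $x_0=Tw_i$ with
$|T|\le C_1R$, choose $t_0\in[T-R,T+R]$ for which the integral of
$|F_i(\cdot,t_0)|^2$ over $|x'|<3R$ is at most its mean. Discarding the part
$|x'|\ge3R$ of $F_i(\cdot,t_0)$, we obtain
\begin{equation}\label{extension}
F_i=E_ig_i\text{ on }B(0,R),\quad\text{where}\quad
\|g_i\|_2^2\lesssim R^{-1}\int_{B(x_0,4R)}|F_i|^2.
\end{equation}

Let $F:=\min_i|F_i|$ and $M:=m(0,20R)$. Theorem~\ref{BCT}, \eqref{energy} and
\eqref{extension} with $x_0=0$ give
$\int_{B(0,R)}F^{2(k+1)/k}\lesssim R^\vep(R^{-1-s}M^2)^{(k+1)/k}$. Also
$\int_{B(0,R)}F\lesssim M$. By H\"older's inequality,
\[
\int_{B(0,R)}F^2\lesssim R^{\vep-(s+1)(k+1)/(k+2)}M^2\le R^{-s-\kappa}M^2
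\]
for small $\vep$, since $s\le k$. This is the first bound.

Next, let $L$ be optimal for $b:=b(0,(C_1+20)R)$. For some $i$, one of the points
$x_0=\pm C_1Rw_i$ is at distance at least $30R$ from $L$, so that
$m(x_0,20R)\lesssim b$. Plancherel's theorem, \eqref{extension} and \eqref{energy}
yield $\int_{B(0,R)}|F_i|^2\lesssim R^{-s}b^2$. The geometric mean of this estimate
and the first bound is the second bound.
\end{proof}

If $m(x,r)>0$, define the magnification $\nu^{x,r}(A):=\nu(x+rA)/m(x,r)$. For a
power of two $R_0\ge2$, let $\cM=\cM(R_0)$ be the set of measures $\sigma$ with
$\sigma(B(0,1))\le1$ and $\sigma(B(0,R))\le R^N$ for all powers of two $R\ge R_0$.
It is compact in the vague topology. The next lemma says that magnifications
which are not close to narrow solutions are rare.

\begin{lemma}\label{sieve}
Let $s$ be admissible and $\vep,\eta>0$. Assume that either $g=m^2$ and
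$0\le t<s+\kappa$, or $g=\gamma$ and $0\le t<s+\kappa/2$. There is $R_0$ with the
following property. If an open set $\cV\subset\cM(R_0)$ contains all narrow
solutions in $\cM(R_0)$, then there are $R_*,R_1,R_2,\ldots\ge2$, $C>0$ and
$a_j\ge0$ with $\sum a_j\le\eta$ such that, for all $\nu$, $\omega$ and $r$,
\[
r^{-d-t}\int_Ym(x,r)^2\,dx\le\sum_ja_j\av g_t(R_jr)+C\av{e^2}_t(R_*r),
\]
where $Y:=\{x\in X_r\mid g(x,r)\ge\vep m(x,r)^2>0\text{ and }\nu^{x,r}\notin\cV\}$.
\end{lemma}

\begin{proof}
If $x\in Y$ and $\nu^{x,r}\notin\cM$, then $m(x,Rr)>R^Nm(x,r)$ for some power of
two $R\ge R_0$. Hence $g(x,Rr)\ge R^{N-2}g(x,r)\ge\vep R^{N-2}m(x,r)^2$. As
$t\le d$, these points contribute at most
$\sum_R\vep^{-1}R^{-2}\av g_t(Rr)$. Fix $R_0$ so that the sum of the coefficients
is at most $\eta/2$.

For every broad solution $\sigma\in\cM$, let $\psi_i^\sigma$ and $C_\sigma$ be
given by Lemma~\ref{broad}, and let $t_0>t$ be the exponent associated there with
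$g$. The Schwartz space is separable in the seminorm
$\|\psi\|:=\sup_{\tau\in\cM}|\psi*\tau(0)|$. We may thus divide these solutions
into countably many classes such that, within the $j$th class, $C_\sigma=C_j$ is
constant and $\|\psi_i^\sigma-\psi_i^{\sigma'}\|\le\frac14$ for all $i$. Let
$T_j\ge C_j$ be large. For $\sigma$ in the $j$th class, let $\cU(\sigma)$ consist
of those $\tau\in\cM$ for which $|\psi_i^\sigma*\tau(0)|>\frac12$ for all $i$ and
\[
\int_{B(0,T_j)}\min_i|\psi_i^\sigma*\tau|^2<2C_jT_j^{-t_0}g_\tau(0,C_jT_j).
\]
Since $g_\tau$ is lower semicontinuous in $\tau$, this is an open neighbourhood of
$\sigma$. Let $\cU_j$ be the union of these sets over the class, and set
$Y_j:=\{x\in X_r\mid\nu^{x,r}\in\cU_j\}$.

Suppose that $x,y\in Y_j$ and $\nu^{x,r}\in\cU(\sigma)$. Then
$|\psi_i^\sigma*\nu^{y,r}(0)|>\frac14$ for all $i$, that is,
$m(y,r)\le4m(x,r)\min_i|\psi_i^\sigma*\nu^{x,r}((y-x)/r)|$. Therefore
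\[
\int_{Y_j\cap B(x,T_jr)}m(y,r)^2\,dy\le32C_jr^dT_j^{-t_0}g(x,C_jT_jr).
\]
Put $R_j:=2C_jT_j$. We have $g(x,C_jT_jr)\le4g(y,R_jr)$ for $y\in B(x,T_jr/2)$,
and this ball lies in $X_{R_jr}$. Summing over a maximal $T_jr$-separated subset
of $Y_j$, we get
\[
r^{-d-t}\int_{Y_j}m(y,r)^2\,dy\le C_j'T_j^{t-t_0}\av g_t(R_jr),
\]
where $C_j'$ does not depend on $T_j$. Choose $T_j$ so that the coefficient is at
most $2^{-j-1}\eta$.

The compact set $\cM\setminus(\cV\cup\bigcup_j\cU_j)$ contains no solutions. Since
$\cP$ is compact, it is covered by the increasing open sets
$\{\tau\mid e_\tau(0,R)>0\}$. Hence $e_\tau(0,R_*)\ge c>0$ on it for some $R_*$. The
remaining points of $Y$ thus satisfy $m(x,r)\le c^{-1}e(x,R_*r)$.
\end{proof}

\begin{lemma}\label{bootstrap}
Every $0\le s<k$ is admissible.
\end{lemma}

\begin{proof}
It suffices to show that, if $s$ is admissible, so is every
$0\le t<\min\{k,s+\kappa\}$. Take $x=0$ and $R=1$ in \eqref{admissible}, and
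restrict $\nu$ to $B(0,4)$. Let $\omega:=\frac14\dist(\cdot,B(0,1))$ and
$S(r):=\av{m^2}_t(r)$. Given $\rho<\frac18$, apply Lemma~\ref{sieve} with $g=m^2$,
$\vep=1$ and
\[
\cV:=\Bigl\{\tau\in\cM\ \Big|\ \int_{B(0,1/8)}m_\tau(z,\rho)^2\,dz<2C\rho^{d+k}\Bigr\},
\]
where $C$ is as in \eqref{narrowa}. This set is open, because almost all spheres
of radius $\rho$ are null for a given measure. The term $\av{e^2}_t(R_*r)$ vanishes
for $r\le r_1$, where $r_1$ does not depend on $\nu$. For these $r$,
\eqref{average} gives
\[
S(\rho r)\lesssim\rho^{k-t}S(r)+\rho^{-d-t}\eta\sup_{r'\ge r}S(r').
\]
Choosing first $\rho$ and then $\eta$, we get $S(\rho r)\le\sup_{r'\ge r}S(r')$.
Since $S(r)\lesssim r^{-t}m(0,4)^2$ for all $r$, it follows by induction that
$S(r)\lesssim_tm(0,4)^2$.
\end{proof}

The next two lemmas hold for arbitrary measures. They handle the scales at which
$\nu$ is close to a plane.

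\begin{lemma}\label{tilt}
Let $V,W\in G(d,k)$ and $\tau:=\|P_V-P_W\|$. Then
\begin{align}
\tau m(x,r)&\lesssim\delta_V(x,2r)+\gamma_W(x,2r)^{1/2},\label{tilta}\\
\tau m(x,r)&\lesssim\delta_V(x,2r)+\delta_W(x,2r)+\tau\gamma_W(x,2r)^{1/2}.
\label{tiltb}
\end{align}
\end{lemma}

\begin{proof}
Let $x=0$ and $r=1$. Choose unit vectors $u\in V$ and $w\in W^\perp$ with
$P_W^\perp u=\tau w$, and a cutoff $\chi$ in $B(0,2)$ which equals $1$ on $B(0,1)$.
For $\varphi(z):=\chi(z)^2\,(z-z')\cdot w$, we have
\[
\partial_u\varphi=\tau\chi^2+2\chi\,\partial_u\chi\,(z-z')\cdot w,\qquad
\partial_u\varphi-\partial_{P_Wu}\varphi
=\tau\chi^2+2\tau\chi\,\partial_w\chi\,(z-z')\cdot w.
\]
Integrate with respect to $d\nu(z)\chi(z')^2d\nu(z')$, use the Cauchy--Schwarz
inequality in the last terms and divide by $\int\chi^2\,d\nu$.
\end{proof}

\begin{lemma}\label{flat}
If $n_0$ is large enough, there is $C_0$ such that, for all $0<\rho<10^{-3}$,
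\[
\rho^{-d-k}\int_{B(0,1/8)}\delta(z,\rho)^2\,dz\le
C_0\rho^2(\delta^2+\gamma)+C_\rho(\min\{b,\delta\}^2+e^2),
\]
where the coefficients on the right are evaluated at $(0,1)$.
\end{lemma}

\begin{proof}
Since $\delta(z,\rho)\le C_\rho\delta$, we may assume that $b\le\delta$. Let $L$ be
optimal for $b$. If $\dist(z,L)\ge2\rho$, then
$\delta(z,\rho)\le m(z,\rho)\le\rho^{-2}b$. The other points $z$ form a set of
measure $O(\rho^{d-k})$, and it suffices to prove that they satisfy
\begin{equation}\label{goal}
\delta(z,\rho)\lesssim\rho^{k+1}\Theta+C_\rho(b+e),\quad\text{where }
\Theta:=\delta+\gamma^{1/2}+b+e.
\end{equation}
Move the origin to the point of $L$ nearest to $z$, without changing the meaning
of $b$, $\delta$, $\gamma$ and $e$. Now $L=W$ is a subspace, and we use coordinates
$(x,y)\in W\times W^\perp$. By \eqref{tilta}, $\delta_W(0,\frac14)\lesssim\Theta$.

Let $\chi(y)$ be a cutoff in $|y|<\frac18$ which equals $1$ for $|y|\le\frac1{16}$.
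Let $a$ and $h$ be the projections of $\chi\nu$ and $y\chi\nu$ onto $W$, restricted
to $|x|<\frac18$. Denote by $\|\cdot\|_{-j}$ the norm dual to compactly supported
$C^j$ functions on this ball. Then $\|\nabla a\|_{-n_0}\lesssim\Theta$. For $\Phi$
supported in $\{|x|<\frac18,|y|<\frac18\}$, Taylor's formula gives
\begin{equation}\label{taylor}
\int\Phi\,d\nu=\int\Phi(x,0)\,da+\int\nabla_y\Phi(x,0)\cdot dh+O(b\|\Phi\|_{C^2}).
\end{equation}
Let $p(\xi,\zeta)=\sum_\alpha p_\alpha(\xi)\zeta^\alpha$ be optimal for $e$. Applying
\eqref{taylor} to $\Phi=p(\partial)(\varphi(x)y^\alpha\chi(y))$ for
$|\alpha|\le2n+1$, we find that
\[
\Bigl\|p_\alpha(-\partial)a+\sum_jp_{\alpha-1_j}(-\partial)h_j\Bigr\|_{-2n-2}
\lesssim b+e,
\]
where $1_j$ is the $j$th unit multi-index. The matrix of this system maps $(a,h)$
to the coefficients of the polynomial $\zeta\mapsto p(\xi,\zeta)(a+h\cdot\zeta)$. It
is injective for real $\xi\ne0$, since $p$ does not vanish on $\R\xi+W^\perp$. Its
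maximal minors are homogeneous polynomials. Multiplying their squares by suitable
powers of $|\xi|^2$ and adding, we obtain a homogeneous elliptic polynomial $q$ of
positive degree, whose ellipticity is uniform by compactness. By Cramer's rule,
$\|q(\partial)a\|_{-n_1}+\|q(\partial)h\|_{-n_1}\lesssim b+e$ for some
$n_1=n_1(d,n)$. We fix $n_0:=n_1+2$.

Subtract from $a$ and $h$ the convolutions of a fundamental solution of
$q(\partial)$ with localisations of $q(\partial)a$ and $q(\partial)h$. These
convolutions have $\|\cdot\|_{-n_1}$-norm $O(b+e)$, and the remainders $\tilde a$ and
$\tilde h$ are annihilated by $q(\partial)$ in $|x|<\frac19$. By interior estimates,
$|\nabla\tilde a|\lesssim\Theta$ in $|x|<\frac1{10}$. Hence
$M:=a(\{|x|<\frac1{12}\})\lesssim|a_0|+\Theta$, where $a_0:=\tilde a(0)$. Since
$|h|(\{|x|<\frac1{12}\})\le(Mb)^{1/2}$, the $C^2$-norm $H$ of $\tilde h$ in
$|x|<\frac1{16}$ satisfies $H\lesssim(Mb)^{1/2}+b+e$. Thus $H\lesssim\Theta$ and
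\[
H\le C(|a_0|b)^{1/2}+C\theta,\quad\text{where }\theta:=\rho\Theta+(b+e)/\rho.
\]
If $H\le2C\theta$ or $H\ge|a_0|$, then $H\lesssim\theta$, and we set $A:=0$.
Otherwise, $H^2\lesssim|a_0|b$, and we set $A:=\nabla\tilde h(0)/a_0$. In both cases,
$A\colon W\to W^\perp$ satisfies $\|a_0A-\nabla\tilde h(0)\|\lesssim\theta$ and
$\|A\|H\lesssim b$.

Let $\varphi\in\cT_{n_0}(z,\rho)$ and let $u\in W$ be a unit vector. By
\eqref{taylor} and an integration by parts,
$\rho\int\partial_{u+Au}\varphi\,d\nu$ differs by at most $C_\rho(b+e)$ from
\[
\rho\int_W\bigl(-\varphi\,\partial_u\tilde a
+(\tilde aAu-\partial_u\tilde h)\cdot\nabla_y\varphi
+\tilde h\cdot\nabla_y\partial_{Au}\varphi\bigr)\,dx
=O(\rho^{k+1}\Theta+\rho^k\theta+\rho^{k-1}b).
\]
Here we used that $\|A\|\le1$. Thus the graph of $A$ witnesses \eqref{goal}.
\end{proof}

\begin{lemma}\label{defect}
For every $\eta>0$, there are $0<\lambda\le\frac14$ and $C$ such that
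$\tent{\delta^2}\le\eta\tent\gamma+C\tent{e^2}$ for all finite $\nu$ and all
$\lambda$-Lipschitz $\omega$ with $\inf\omega>0$.
\end{lemma}

\begin{proof}
Combine Lemma~\ref{flat} with \eqref{average}, and fix a small $\rho$. This gives
\[
\tent{\delta^2}\le\tfrac\eta2\tent\gamma+C_\eta\tent{\min\{b,\delta\}^2}
+C_\eta\tent{e^2}.
\]
Let $Y$ be the set of pairs $(x,r)$ with $\min\{b,\delta\}\ge\vep m>0$. Outside $Y$,
we have $\min\{b,\delta\}^2\le\vep\gamma$, and on $Y$, we have $\gamma\ge\vep m^2$. So
it suffices to prove, for every $\vep>0$, that
$\tent{m^2\mathbf 1_Y}\le2\vep\tent\gamma+C\tent{e^2}$.

By Lemma~\ref{bootstrap}, we may use Lemma~\ref{sieve} with $g=\gamma$, $t=k$ and
$\eta=\vep$. This fixes $R_0$. For a large $R$, let $\cV$ be the set of measures in
$\cM$ for which
\[
\int_{B(0,R)}\frac{\gamma(z,1)\delta(z,1)}{m(z,2)}\,dz<
CR^{-c}\Bigl(1+\int_{B(0,2R)}\gamma(z,2)\,dz\Bigr),
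\]
with $C$ and $c$ as in \eqref{narrowb}. Both sides are continuous on $\cM$ by
dominated convergence, so $\cV$ is open, and it contains the narrow solutions. The
part of $Y$ where $\nu^{x,r}\notin\cV$ contributes at most
$\vep\tent\gamma+C\tent{e^2}$.

Let $Y'$ be the set of $x\in X_r$ with $(x,r)\in Y$ and $\nu^{x,r}\in\cV$. For
$x\in Y'$, we have
\[
m(x,r)^2\le\vep^{-2}R_0^N\frac{\gamma(x,r)\delta(x,r)}{m(x,2r)}\quad\text{and}\quad
r^dm(x,r)^2\lesssim\vep^{-1}\int_{B(x,r)}\gamma(z,2r)\,dz.
\]
Summing the inequality defining $\cV$ over a maximal $Rr$-separated subset of $Y'$,
we obtain
\[
\int_{Y'}m(x,r)^2\,dx\lesssim\vep^{-3}R_0^NR^{-c}\int_{Y'+B(0,2Rr)}\gamma(z,2r)\,dz.
\]
Choose $R$ large and $\lambda:=1/(2R)$. Then $Y'+B(0,2Rr)\subset X_{2r}$, and this
part contributes at most $\vep\tent\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{square}]
Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on
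$[2,\infty)$. With a standard mollifier $\vartheta$ in $B(0,1)$, define
\[
\Omega(x,r):=\int\zeta\bigl(\omega(x-rz)/r\bigr)\vartheta(z)\,dz.
\]
Then $r^j|\nabla^j\Omega|\lesssim_j1$. As $\omega$ is $\frac14$-Lipschitz,
differentiation under the integral shows that
$r|\nabla\Omega|\le\frac13r\partial_r\Omega$. The function $\Omega(x,\cdot)$ increases
from $0$ to $1$ within $[\frac49\omega(x),\frac43\omega(x)]$.

Let $\phi$ be smooth, with $\phi'<0$ on $[0,1)$ and $\phi=0$ on $[1,\infty)$. Writing
$z=(x-y)/r$, set
\[
G(x,r):=\int\phi(|z|^2)\,d\nu(y),\qquad F(x,r):=\int z\,\phi(|z|^2)\,d\nu(y).
\]
Then $|F|\le G$ and, for every $W\in G(d,k)$,
\begin{equation}\label{monotone}
r^{k+1}\partial_r(r^{-k}G)=-r\Div(P_WF)+2\int|\phi'(|z|^2)|\,|P_W^\perp z|^2\,d\nu(y).
\end{equation}
Fix $r$, and take a smooth partition of unity $\{\chi_j\}$ at scale $r$ subordinate
to boundedly overlapping balls $B(x_j,r)$. Let $W_j$ be optimal for
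$\delta_j:=\delta(x_j,8r)$, and write $P_j:=P_{W_j}$. Multiply \eqref{monotone} for
$W=W_j$ by $\Omega\chi_j$, sum over $j$ and integrate with respect to $\nu$.

The last term of \eqref{monotone} contributes at least a constant times
$r^{-d}\int_{X_{cr}}\gamma(x,cr)\,dx$ for a small $c>0$. Indeed, if $x\in X_{cr}$,
then on $B(x,cr)$ we have $\Omega=1$ and $\chi_j\gtrsim1$ for some $j$.

Since $\sum_j\nabla\chi_j=0$, the divergence terms add up to
\begin{equation}\label{three}
-\sum_jr\Div(\Omega\chi_jP_jF)+\sum_j\chi_jr\nabla\Omega\cdot P_jF
+\sum_{i,j}\Omega\chi_ir\nabla\chi_j\cdot(P_j-P_i)F.
\end{equation}
The field $z\phi(|z|^2)$ is the gradient of a test function. Hence
$r^l|\nabla^lP_jF|\lesssim_l\delta_j$ on $B(x_j,r)$, and the $j$th term of the first
sum has integral $O(\delta_j^2)$. The second sum is at most
$\frac13Gr\partial_r\Omega$ in absolute value.

Consider a nonzero term of the third sum. Put $\tau:=\|P_i-P_j\|$,
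$\bar\delta:=\delta_i+\delta_j$, $M:=m(x_i,2r)$ and
$\bar\gamma:=\gamma_{W_i}(x_i,4r)$. Its integral is bounded by a constant times both
$\bar\delta M$ and $\tau M(\bar\delta+\bar\gamma^{1/2})$, the latter by splitting
$F=P_iF+P_{W_i}^\perp F$. By \eqref{tiltb}, either $M\lesssim\bar\gamma^{1/2}$ or
$\tau M\lesssim\bar\delta$. So the integral is
$O(\bar\delta^2+\bar\delta\bar\gamma^{1/2})$. By \eqref{tilta} with $V=W_i$ and with $W$
optimal for $\gamma(x_i,8r)$, we have $\bar\gamma\lesssim\delta_i^2+\gamma(x_i,8r)$.

Only indices with $\omega(x_j)\le3r$ occur. The sums of $\delta_j^2$ and of
$\gamma(x_j,8r)$ over them are bounded by constants times $r^k\av{\delta^2}_k(9r)$ and
$r^k\av\gamma_k(9r)$. Now integrate with respect to $r^{-k}\,dr/r$, and use the
identity $\int_0^\infty\partial_r(\Omega r^{-k}G)\,dr=0$. We obtain
\[
\iint r^{-k}G\,\partial_r\Omega\,dr\,d\nu+\tent\gamma\lesssim
\tent{\delta^2}+\tent{\delta^2}^{1/2}\tent\gamma^{1/2},
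\]
with a constant independent of $\lambda\le\frac14$. On the support of
$\partial_r\Omega$, we have $r^{-k}G\gtrsim\omega(x)^{-k}m(x,\omega(x)/5)$. The claim
follows from Young's inequality and Lemma~\ref{defect} with a small $\eta$.
\end{proof}

We can now prove the main theorem. In the last step, we pass from flatness to
projections through a conical energy, as Chang and Tolsa \cite{CT} do in their
work on analytic capacity.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $f:=d\mu/d|\mu|$. By compactness, every $v_0\notin\Gamma^k$ is the centre of a
closed ball $K$ for which there are $\pi_0\in G(d,k)$ and $c_0>0$ such that
\begin{equation}\label{transversal}
\begin{split}
&\text{if $v\in K$ and $W\in G(d,k)$ contains a unit vector $u$ with }
|P_{\pi_0}u|\le2c_0,\\
&\text{then $|\bA(w)v|\ge c_0$ for some unit vector $w\in W^\perp$.}
\end{split}
\end{equation}
In particular, $K$ is disjoint from $\Gamma^k\supset\cN^{k-1}$, so we may take
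$\cP:=\{|\bA(\xi)v|^2\mid v\in K\}$. If the theorem fails, then, for one of these
balls, $f$ lies in the interior of $K$ on a subset of $E$ of positive measure.

Fix $3^d$ shifted dyadic grids such that every ball lies in a cube $Q$ from one of
them whose side length $\ell(Q)$ is comparable to the radius. By martingale
convergence and Egorov's theorem, there are an open set $U'\Subset U$, a compact set
$F\subset E$ and $r_1>0$ with the following properties. The measure
$\nu:=|\mu||_{U'}$ satisfies $\nu(F)>0$, and every cube $Q$ with $\ell(Q)\le r_1$
which meets $F$ lies in $U'$ and has $\nu$-average $f_Q\in K$. From now on,
constants may depend on these objects and on $\cA$, but not on the parameters $M$
and $r_0$ below.

Let $\Delta_Pf$ be the martingale differences of $f$, and set
\[
a(Q):=\ell(Q)\nu(Q)+\sum_{P\subset Q}\frac{\ell(P)}{\ell(Q)}\|\Delta_Pf\|_{L^1(\nu)}.
\]
By the Cauchy--Schwarz inequality and orthogonality,
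$\sum_{\ell(Q)\le r_1}a(Q)^2/\nu(Q)<\infty$, the sum being over cubes of positive
measure. Suppose that $Q\supset B(x,r)$ meets $F$, and that
$r\approx\ell(Q)\le r_1$. Let $v:=f_Q$, $p:=|\bA(\xi)v|^2$,
$\varphi\in\cT_{2n+1}(x,r)$ and $\Phi:=\bA(\partial)v\varphi$. Testing $\cA\mu=0$
with $\Phi$, we get
\[
r^{2n}\int p(\partial)\varphi\,d\nu=
\sum_{|\alpha|=n}\int r^{2n}\partial^\alpha\Phi\cdot A_\alpha(f_Q-f)\,d\nu+O(r\nu(Q)).
\]
The functions $r^{2n}\partial^\alpha\Phi$ are $O(1/r)$-Lipschitz. Expanding $f-f_Q$
into martingale differences, we conclude that $e(x,r)\lesssim a(Q)$.

Let $M\ge1$ and $r_0>0$. Call a ball $B(y,s)$ \emph{heavy} if $y\in F$, $s\ge r_0$
and $m(y,s)>Ms^k$. With $\lambda$ from Proposition~\ref{square}, define
\[
\omega(x):=\max\Bigl\{r_0,\ \lambda\dist(x,F),\
\sup_{B(y,s)\text{ heavy}}(11s-\lambda|x-y|)\Bigr\}.
\]
If $x\in X_r$, there is $y\in F$ with $|x-y|\le r/\lambda$, and no ball $B(y,s)$ with
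$s\ge r$ is heavy. For small $r$, we thus find a cube $Q\supset B(x,2r/\lambda)$ as
above with $\nu(Q)\lesssim M\ell(Q)^k$. For the other $r$, we use $e\lesssim m$.
Therefore
\begin{equation}\label{smallo}
\tent{e^2}\lesssim1+\sum_{\ell(Q)\le r_1}\frac{a(Q)^2}{\nu(Q)}
\min\Bigl\{M,\frac{\nu(Q)}{\ell(Q)^k}\Bigr\}=o(M)
\end{equation}
as $M\to\infty$ by dominated convergence, uniformly in $r_0$.

Let $Z$ be the union of the balls $B(y,11s/\lambda)$ over all heavy balls $B(y,s)$.
If a heavy ball has $\omega(y)>22s$, there is a heavy ball $B(y',s')$ with $s'>2s$ and
$B(y,11s/\lambda)\subset B(y',11s'/\lambda)$. The radii of heavy balls are bounded, so
those with $\omega(y)\le22s$ already generate $Z$. By the $5r$-covering theorem, there
are disjoint balls $B(y_i,s_i)$ among them such that the balls
$B(y_i,55s_i/\lambda)$ cover $Z$. The latter are not heavy, whence
$\nu(Z)\lesssim M\sum s_i^k$. On $B(y_i,s_i)$, we have $10s_i\le\omega\le23s_i$. So
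Proposition~\ref{square} gives
\[
M\nu(Z)\lesssim M^2\sum_is_i^k\lesssim
\int\frac{m(x,\omega(x)/5)}{\omega(x)^k}\,d\nu(x)=o(M).
\]
The sets $Z$ increase as $r_0$ decreases. Fixing a large $M$, we obtain a Borel set
$F_0\subset F$ with $\nu(F_0)>0$ which avoids all of them. Thus
\begin{equation}\label{density}
m(x,r)\le Mr^k\quad\text{for all }x\in F_0\text{ and }r>0.
\end{equation}
Moreover, $\omega=r_0$ on $F_0$, and $\tent{\gamma+e^2}$ is bounded independently of
$r_0$.

Let $\mathcal C:=\{z\mid|P_{\pi_0}z|\le c_0|z|\}$. We claim that, for all $x$ and $r$,
\begin{equation}\label{pairs}
\nu\times\nu\{(y,z)\in B(x,r)^2\mid y-z\in\mathcal C,\ |y-z|\ge r/4\}
\lesssim(\gamma+e^2)(x,2r).
\end{equation}
Let $r=1$, and let $L=z_0+W$ be optimal for $b(x,2)$. If $|P_{\pi_0}u|>2c_0$ for all
unit vectors $u\in W$, then $|P_W^\perp z|\gtrsim|z|$ on $\mathcal C$, and
\eqref{pairs} follows from Chebyshev's inequality. Otherwise, let $p$ be optimal for
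$e(x,2)$. By \eqref{transversal}, $p(w)\ge c_0^2$ for a unit vector $w\in W^\perp$. For
a cutoff $\chi$ in $B(x,2)$ which equals $1$ on $B(x,1)$,
\[
p(\partial)\bigl(\chi(z)((z-z_0)\cdot w)^{2n}\bigr)=(2n)!\,p(w)\chi(z)+O(\dist(z,L)).
\]
Hence $m(x,1)\lesssim e(x,2)+\gamma(x,2)^{1/2}$, which implies \eqref{pairs}.

Let $\nu_0:=\nu|_{F_0}$. If $y\in F_0$, $|y-z|\le r/2$ and $r\ge2r_0$, then every
$x\in B(y,r/2)$ lies in $X_r$ and satisfies $y,z\in B(x,r)$. Integrating \eqref{pairs}
over $x\in X_r$ with respect to $r^{-d-k}\,dx\,dr/r$, and letting $r_0\to0$, we get
\[
\iint_{y-z\in\mathcal C\setminus\{0\}}|y-z|^{-k}\,d\nu_0(y)\,d\nu_0(z)<\infty.
\]
Let $O:=\{\pi\mid\|P_\pi-P_{\pi_0}\|<c_0/2\}$. For $\pi\in O$ and $z\notin\mathcal C$, we
have $|P_\pi z|\ge c_0|z|/2$. The set $\{\pi\mid|P_\pi z|\le r\}$ has measure
$O((r/|z|)^k)$ by \cite[Lemma 3.11]{Mat}. Together with \eqref{density}, these facts
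yield
\[
\sup_{r>0}\int_Or^{-k}\,\nu_0\times\nu_0\{(y,z)\mid|P_\pi(y-z)|\le r\}\,d\pi<\infty.
\]
By Fatou's lemma, for almost all $\pi\in O$, the projection of $\nu_0$ onto $\pi$ has
finite lower $k$-density almost everywhere. It is therefore absolutely continuous
\cite[Theorem 2.12]{Mat}. Thus $\cH^k(P_\pi E)>0$ for almost all $\pi\in O$, which
contradicts $\cI^k(E)=0$.
\end{proof}

\begin{remark}\label{hausdorff}
The derivation of \eqref{density} uses only that $K\cap\cN^{k-1}=\emptyset$. Hence, on
$\cH^k$-null sets, the polar lies in $\cN^{k-1}$. This is the statement on Hausdorff
measure conjectured in \cite{ADHR}. We make no claim of priority for it, and record it
only for comparison with the next theorem.
\end{remark}

We turn to the optimality of $\Gamma^k$. Identify symmetric $n$-tensors with
homogeneous polynomials $v(\xi)$ of degree $n$. The \emph{iterated divergence} is
$\Div^n(\sum\mu_\alpha\xi^\alpha):=\sum\partial^\alpha\mu_\alpha$. Its symbol is
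$\bA(\xi)v=v(\xi)$, so it contains the principal parts of all scalar equations of order
$n$.

\begin{theorem}\label{theorem2}
Let $\cA=\Div^n$, and let $K$ be a closed ball in the interior of $\Gamma^k$ with
$0\notin K$. There are a compact set $E\subset\R^d$ with $\cI^k(E)=0$, a nonzero finite
positive measure $\nu$ on $E$, a Borel function $f\colon E\to K$ and
$g\in L^1(\R^d)$ such that $f\nu+g\,dx$ is $\cA$-free and compactly supported.
\end{theorem}

The construction is a relative of the Venetian blinds (see \cite{Fa}) and of the set of
Joyce and M\"orters \cite{JM}. Bending a flat solution by an angle $\tau$ deals with a
set of projections of measure about $\tau$, and it moves the polar by a martingale step
of variance $O(\tau^2)$. Between the bendings, we jump to another plane of $\cW_k(v)$,
which costs arbitrarily little.

A \emph{piece} is a pair $(v,\rho)$, where $v$ is a polynomial as above and
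$0\le\rho\in C_c^\infty(\R^d)$. Its mass is $\int\rho>0$. A finite family
$\{(v_j',\rho_j')\}$ is an \emph{$\vep$-refinement} of $\{(v_i,\rho_i)\}$ if the total
masses differ by less than $\vep$ and $\sum v_j'\rho_j'-\sum v_i\rho_i+g$ is $\cA$-free
for some $g$ with $\|g\|_{L^1}<\vep$. We also require that $g$ and all $\rho_j'$ are
supported in the $\vep$-neighbourhood of $\bigcup\spt\rho_i$. We shall repeatedly use the
following consequence of upper semicontinuity. If $S$ is compact and
$\cH^k(P_\pi S)<\vep$ for all $\pi$ in a compact set, then the same holds for a closed
neighbourhood of $S$. So such bounds survive all sufficiently fine later refinements.

\begin{lemma}\label{split}
Let $(v,\rho)$ be a piece, $W\in\cW_k(v)$, $0<\tau\le1$ and $\vep>0$. Given unit vectors
$u\in W$ and $w\in W^\perp$, set $W_t:=(W\cap u^\perp)+\R(u+tw)$. There is an
$\vep$-refinement $\{(v+\tau v',\rho_+),(v-\tau v',\rho_-)\}$ of $(v,\rho)$ with
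$|v'|\lesssim|v|$ and $\int\rho_\pm=\frac12\int\rho$ such that
$\cH^k(P_\pi\spt\rho_+)<\vep$ whenever $P_\pi$ is not injective on $W_t$ for some
$t\in[0,\tau]$.
\end{lemma}

\begin{proof}
Use coordinates $(x,y)\in W\times W^\perp$ with $x_1$ along $u$. Since $v$ vanishes on
$W^\perp$, we may write $v=\sum_{i=1}^k\xi_iq_i(\xi)$ with $|q_i|\lesssim|v|$. For every
$W^\perp$-valued distribution $T$, the field
\[
\Psi(T):=\sum_{i=1}^k(\xi\cdot\partial_{x_i}T)\,q_i(\xi)-(\Div T)\,v
\]
is $\cA$-free, because both terms contribute $\sum_iq_i(\partial)\partial_{x_i}\Div T$ to
$\cA\Psi(T)$. Below, error terms are measured in total variation.

Divide $W^\perp$ into cubes $Q_j$ of side $\eta$ with centres $y_j$, and set
$a_j(x):=\int_{Q_j}\rho(x,y)\,dy$. Let $T$ be the superposition, with weight $\rho$, of the
oriented segments from $(x,y)$ to $(x,y_j)$, where $y\in Q_j$. Then
$\Psi(T)=\sum_jv\sigma_j-v\rho+O(\eta)$, where $\sigma_j$ is the measure $a_j\,dx$ on
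$W+y_j$. Fix a small $\eta$. There are only finitely many nonzero $\sigma_j$.

Let $h$ be a piecewise linear $1$-periodic function. Let $T$ now be the superposition, with
weights $a_j$, of the segments from $(x,y_j)$ to $(x,y_j+h(Rx_1)w/R)$, and let
$\tilde\sigma_j$ be the image of $\sigma_j$ under this displacement. With
$v':=(\xi\cdot w)q_1$,
\[
\Psi(T)=\sum_j\bigl(v+h'(Rx_1)v'\bigr)\tilde\sigma_j-\sum_jv\sigma_j+O(1/R).
\]

To define $h$, fix a large integer $l$ and start from the zero function on $[0,1]$. At each
step, on every interval of linearity with slope $i\tau/l$, $|i|<l$, replace the graph by a
fine zigzag with the same endpoints and with slopes $(i\pm1)\tau/l$. The slope at a random
point performs a simple random walk, stopped at $\pm\tau$. After finitely many steps, both
sets $\{h'=\pm\tau\}$ have measure as close to $\frac12$ as we wish. For each
$0\le i\le l$, the set $\{h'=\tau\}$ is covered by the disjoint intervals $I$ on which the
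slope first equals $i\tau/l$. If each zigzag is fine enough compared with the previous ones,
then on $I$ the function $h$ is within $|I|/l$ of an affine function with slope $i\tau/l$.

Suppose that $P_\pi$ is not injective on $W_t$, where $0\le t\le\tau$. Choose $i$ with
$|t-i\tau/l|\le1/l$. The Jacobian of $P_\pi$ on $W_{i\tau/l}$ is $O(1/l)$. The part of
$\spt\tilde\sigma_j$ over a translate of $I/R$ lies within $|I|/(Rl)$ of a rectangle which is
parallel to $W_{i\tau/l}$, has one side $O(|I|/R)$ and has its other sides bounded. So the
projection of a small neighbourhood of this part has measure $O(|I|/(Rl))$. Summing, we see
that the projection of a neighbourhood of the set where $h'(Rx_1)=\tau$ has measure $O(1/l)$.
The constant depends only on the functions $a_j$.

Fix $l$ so that this is less than $\vep$, then $h$, and then a large $R$. Add the two fields
$\Psi(T)$ and convolve the sum with a narrow mollifier. The parts of $\sum\tilde\sigma_j$ with
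slopes $\pm\tau$ give $\rho_\pm$ after multiplication by constants close to $1$. All the other
terms are absorbed in $g$.
\end{proof}

We call $(v_0,\pi_0)$ \emph{regular} if, near this pair, there is a smooth map
$(v,\pi)\mapsto W(v,\pi)\in\cW_k(v)$ with $\dim(\pi\cap W(v,\pi)^\perp)=1$.

\begin{lemma}\label{regular}
Almost every pair in $\Gamma^k\times G(d,k)$ is regular.
\end{lemma}

\begin{proof}
We use semialgebraic choice and the generic smoothness of semialgebraic maps, see \cite{BCR}.
By these, it suffices to fix $v\in\Gamma^k$ and to show that the set $S$ of planes $\pi$ with
$\dim(\pi\cap W^\perp)=1$ for some $W\in\cW_k(v)$ has full measure. Since $S$ is
semialgebraic, it is enough to show that it is dense.

Let $Y$ be the set of unit vectors in $\bigcup_{W\in\cW_k(v)}W^\perp$. Choose
$W(\xi)\in\cW_k(v)$ semialgebraically with $\xi\in W(\xi)^\perp$, and divide $Y$ into finitely
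many smooth manifolds $Y_i$. In the manifold $X_i:=\{(\xi,\pi)\mid\xi\in Y_i\cap\pi\}$, the
pairs with $\pi\cap W(\xi)^\perp=\R\xi$ are dense. As $v\in\Gamma^k$, the images of the
projections $X_i\to G(d,k)$ cover $G(d,k)$. By Sard's theorem, almost every $\pi$ is a regular
value of all of them, and such a $\pi$ lies in the closure of $S$.
\end{proof}

\begin{lemma}\label{sweep}
If $(v_0,\pi_0)$ is regular, there are a neighbourhood $O$ of $v_0$ and a compact neighbourhood
$B$ of $\pi_0$ with the following property. For all $\vep>0$, every piece $(\bar v,\rho)$ with
$\bar v\in O$ has an $\vep$-refinement $\{(v_i,\rho_i)\}$ such that $|v_i-\bar v|\le\vep$ and
$\cH^k(P_\pi\bigcup_i\spt\rho_i)<\vep$ for all $\pi\in B$.
\end{lemma}

\begin{proof}
Let $W_0:=W(v_0,\pi_0)$. After fixing orientations, $J(\pi,W):=\det(P_\pi|_W)$ is smooth near
$(\pi_0,W_0)$. Let $u_0$ and $w_0$ be unit vectors spanning $W_0\cap\pi_0^\perp$ and
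$\pi_0\cap W_0^\perp$. For $W$ near $W_0$, let $u$ and $w$ be their normalised projections onto
$W$ and $W^\perp$. For a suitable sign of $w_0$, the derivative of $J(\pi,W_t)$ in $t$ is
positive at $(\pi_0,W_0,0)$. So there is $c>0$ such that, near $(\pi_0,W_0)$ and for small
$\tau$,
\begin{equation}\label{slab}
-c\tau\le J(\pi,W)\le0\quad\text{implies}\quad J(\pi,W_t)=0\text{ for some }t\in[0,\tau].
\end{equation}
By symmetry, $J$ also has a nonzero derivative in $\pi$. Choose a smooth curve $\pi(s)$ through
$\pi(0)=\pi_0$ along which $J(\pi(s),W_0)$ has derivative $-1$ at $0$. Set
$H(\pi,v,s):=J(\pi,W(v,\pi(s)))$. Since $H(\pi(s),v,s)=0$ identically, we have
$\partial_sH=1$ and $\partial_vH=0$ at $(\pi_0,v_0,0)$. Hence there are $C_1$ and $C_2$ such that,
for all small $r$, the following holds when $\dist(\pi,\pi_0)\le r$, $|v-v_0|\le r$ and
$|s|\le3C_1r$:
\[
\tfrac12\le\partial_sH\le2,\quad|\partial_vH|\le C_2r,\quad
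H(\pi,v,-C_1r)<0<H(\pi,v,C_1r).
\]
Let $B$ be the closed $r$-ball around $\pi_0$, let $O:=B(v_0,r/2)$, and assume that $\vep<r/4$.

We attach a label $s$ to each piece, starting with $s=-C_1r$. Split a piece $(v,\rho)$ with
label $s$ by Lemma~\ref{split}, using the plane $W(v,\pi(s))$ and a small fixed $\tau$. Its
children have vectors $v_\pm=v\pm\tau v'$, and we give them the labels
\[
s_-:=s-C_3r\tau\quad\text{and}\quad s_+:=s-C_3r\tau+c\tau/2.
\]
For a suitable $C_3$, independent of $r$ and $\tau$, and for all $\pi\in B$,
\[
H(\pi,v_-,s_-)\le H(\pi,v,s)\quad\text{and}\quad H(\pi,v_+,s_+)\le H(\pi,v,s)+c\tau.
\]
By \eqref{slab} and induction, if a piece satisfies $H(\pi,v,s)\ge0$, then it or one of its
ancestors is a $+$ child to which the projection bound of Lemma~\ref{split} applies for this
$\pi$. We fix $r$ so small that $C_3r\le c/8$.

Discard a piece if $s<-2C_1r$ or $|v-\bar v|>\vep$. Otherwise, keep it and stop splitting it if
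$s\ge C_1r$. Discard the pieces which are still being split after $\lceil32C_1r/(c\tau)\rceil$
generations. Choosing a child at random corresponds to the distribution of mass. Then $v$ is a
martingale, and $s$ is a martingale plus a drift of at least $c\tau/8$ per step. Both
martingales have total variance $O(\tau)$. By Kolmogorov's maximal inequality, the discarded mass
tends to zero with $\tau$, and we absorb the discarded pieces in $g$. Every kept piece has $H>0$
on $B$. The tree is finite, so the errors in Lemma~\ref{split} may be chosen successively so small
that all the requirements hold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem2}]
We construct finite families $\mathcal F_j$ of pieces whose vectors lie in the interior of $K$.
Let $\mathcal F_0$ consist of one piece $(v,\rho)$ of mass $1$. Suppose that $\mathcal F_j$ is
given. By Lemma~\ref{regular} and Fubini's theorem, after an arbitrarily small perturbation of
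its vectors $v_i$, all pairs $(v_i,\pi)$ are regular for almost every $\pi$. The perturbation is
absorbed in the error $g$. Choose a compact set $\Pi_j$ of such planes whose complement has
measure less than $2^{-j}$. For each $i$, cover $\Pi_j$ by finitely many neighbourhoods $B$ from
Lemma~\ref{sweep}. Apply this lemma successively for each of them, with errors so small that the
vectors stay in the corresponding sets $O$ and in the interior of $K$. We obtain a
$2^{-j-2}$-refinement $\mathcal F_{j+1}$ of $\mathcal F_j$ and a compact neighbourhood $E_j$ of
its supports with
\[
\cH^k(P_\pi E_j)<2^{-j}\quad\text{for all }\pi\in\Pi_j.
\]
We make all later refinements so fine that their pieces are supported in $E_j$.

Set $E:=\bigcap_jE_j$. Almost every $\pi$ belongs to infinitely many $\Pi_j$, so $\cI^k(E)=0$.
There are $g_j$, with $g_0=-v\rho$, such that $\sum_{\mathcal F_j}v_i\rho_i+g_j$ is $\cA$-free
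and $(g_j)$ converges in $L^1$. All supports lie in a fixed ball. Along a subsequence,
$\sum_{\mathcal F_j}\rho_i$ converges weakly to a measure $\nu$ on $E$ of mass at least $\frac12$,
and $\sum_{\mathcal F_j}v_i\rho_i$ converges weakly to $f\nu$. Since $K$ is closed and convex, $f$
takes values in $K$.
\end{proof}

\section{Examples}\label{examples}

In this section, we compare the three cones. The first example shows that Theorem~\ref{main} is
stronger than \cite[Theorem 1.3]{ADHR}.

\begin{example}\label{surface}
Let $\cA:=\partial_1^3+\partial_2^3+\partial_3^3+\partial_4^3$ act on signed measures in $\R^4$,
and let $k=2$. A cubic form has a nontrivial zero in every plane. Hence $\Lambda^2=\R$, and the
theorem of \cite{ADHR} gives only $|\mu|\ll\cI^1$. The $2$-planes contained in $Z_1$ are the real
lines on the Fermat cubic surface. This surface is smooth, so there are finitely many of them. By
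Corollary~\ref{corollary}, every solution satisfies $|\mu|\ll\cI^2$. The dimension $2$ cannot be
increased, since $Z_1$ contains the plane $\{\xi_1=-\xi_2,\ \xi_3=-\xi_4\}$. Here
$\Gamma^2=\{0\}$, whereas $\Lambda^2\cap\cN^2=\R$.
\end{example}

The second example shows that $\Gamma^k$ cannot be replaced by $\cN^{k-1}$.

\begin{example}\label{curve}
Let $\cA:=\Div^3$ in $\R^3$ and $k=2$. Every cubic form vanishes on some line in each plane, so
$\Gamma^2$ is the whole space. The closed cone $\cN^1$ consists of the cubics with a real linear
factor, and it does not contain $v_0:=\xi_1^3+\xi_2^3+\xi_3^3$. Apply Theorem~\ref{theorem2} to a
small ball around $v_0$. Since $E$ is Lebesgue null, we obtain a solution $\mu$ with $|\mu|(E)>0$
and $\cI^2(E)=0$, whose polar on $E$ is as close to $v_0/|v_0|$ as we wish and lies outside
$\cN^1$. By Remark~\ref{hausdorff}, this is impossible if $\cH^2(E)=0$. So the optimal constraints
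for Hausdorff and integral-geometric null sets are different.
\end{example}

\begin{remark}\label{open}
Theorem~\ref{theorem2} shows that Theorem~\ref{main} cannot be improved as a statement about all
operators, up to the boundary of $\Gamma^k$. It does not say that $\Gamma^k$ is attained for each
individual operator. The bending in Lemma~\ref{split} moves the polar in the direction $v'$, and
for a given operator such a direction need not be available. In particular, we do not know whether
every signed measure solving $(\partial_1^3+\partial_2^3+\partial_3^3)\mu=0$ in $\R^3$ satisfies
$|\mu|\ll\cI^2$. Example~\ref{curve} shows that the answer is negative if the coefficients of this
equation, written in divergence form, may be perturbed by arbitrarily small Borel functions and
the third order divergence of an $L^1$ field is allowed on the right hand side.
\end{remark}

\begin{thebibliography}{99}

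\bibitem{Al} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2)
\textbf{95} (1972), 417--491.

\bibitem{AR} A. Arroyo-Rabasa, \emph{Complex-ellipticity, dimensional estimates and plane wave
rigidity in $BV^{\mathbb A}$}, arXiv:2606.12061.

\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch and F. Rindler, \emph{Dimensional
estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal.
\textbf{29} (2019), 639--658.

\bibitem{Ay} R. Ayoush, \emph{On finite configurations in the spectra of singular measures},
Math. Z. \textbf{304} (2023).

\bibitem{AW} R. Ayoush and M. Wojciechowski, \emph{On dimension and regularity of vector-valued
measures under Fourier analytic constraints}, Illinois J. Math. \textbf{66} (2022).

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya
conjectures}, Acta Math. \textbf{196} (2006), 261--302.

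\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on
multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem{BrG} Yu. A. Brudnyi and M. I. Ganzburg, \emph{On an extremal problem for polynomials in
$n$ variables}, Math. USSR Izv. \textbf{7} (1973), 345--356.

\bibitem{CT} A. Chang and X. Tolsa, \emph{Analytic capacity and projections}, J. Eur. Math. Soc.
\textbf{22} (2020), 4121--4159.

\bibitem{DS} G. David and S. Semmes, \emph{Analysis of and on Uniformly Rectifiable Sets},
American Mathematical Society, 1993.

\bibitem{DGPR} G. De Philippis, L. Gennaioli, A. Pigati and F. Rindler, \emph{Scale-invariant
bounds on thin sets for measures satisfying a first-order PDE and the anisotropic Michael--Simon
inequality}, arXiv:2609.34573.

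\bibitem{DR} G. De Philippis and F. Rindler, \emph{On the structure of $\cA$-free measures and
applications}, Ann. of Math. (2) \textbf{184} (2016), 1017--1039.

\bibitem{Fa} K. J. Falconer, \emph{Sets with prescribed projections and Nikodym sets}, Proc.
London Math. Soc. (3) \textbf{53} (1986), 48--64.

\bibitem{Fu} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic
Theory Dynam. Systems \textbf{28} (2008), 405--422.

\bibitem{JM} H. Joyce and P. M\"orters, \emph{A set with finite curvature and projections of zero
length}, J. Math. Anal. Appl. \textbf{247} (2000), 126--135.

\bibitem{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge
University Press, 1995.

\bibitem{St} D. Stolyarov, \emph{Dimension estimates for vectorial measures with restricted
spectrum}, J. Funct. Anal. \textbf{284} (2023).

\end{thebibliography}

\end{document}
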